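\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\def \mbr {{\mathbb R}}
\def \mci {{\mathcal I}}
\def \mck {{\mathcal K}}
\def \mcm {{\mathcal M}}
\def \mco {{\mathcal O}}
\def \mcu {{\mathcal U}}
\def \mcw {{\mathcal W}}
\def \p {\partial}
\def \eps {\epsilon}
\def \supp {\operatorname{supp}}

\begin{document}
\title[Nonlinear waves on non-smooth spacetimes]{Inverse problems for nonlinear wave equations on non-smooth spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the determination of a non-smooth Lorentzian metric from nonlinear waves that are sent and received near one observer. Suppose that the wave operator has Lipschitz coefficients and that light rays do not branch. This covers $C^{1,1}$ metrics and impulsive gravitational plane waves. For nonlinear terms of order at least four, we show that the source-to-solution map determines the conformal class in the whole causal diamond, and the metric itself for a pure power. Under slightly stronger assumptions we also treat cubic terms and quadratic derivative terms. No condition is placed on conjugate points.
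\end{abstract}

\maketitle

\section{Introduction}
Let $M=\mbr^{1+3}$, with points $x=(t,y)$ and covectors $\xi=(\xi_0,\eta)$. Let $g$ be a Lorentzian metric on $M$ of signature $(-,+,+,+)$ for which $t$ is a time function. With $|g|=-\det g$ and the summation convention, its wave operator is
\[
\square_g=|g|^{-1/2}\p_j\big(|g|^{1/2}g^{jk}\p_k\big)=g^{jk}\p_j\p_k+\Gamma^j\p_j,\qquad \Gamma^j=\square_g x^j .
\]
Kurylev, Lassas and Uhlmann \cite{KLU} discovered that local measurements for a nonlinear equation $\square_g u+w(x,u,\nabla u)=f$ can determine the conformal class of a time-dependent metric far from the observer. Their theorem, and the theory that has grown from it, concern smooth metrics. Many spacetimes of physical interest are not smooth. The metric is only $C^{1,1}$ where the density of a star jumps, and it is only Lipschitz across an impulsive gravitational wave. In this paper we solve the inverse problem at this level of regularity.

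We first describe the measurement. We write $p\le q$ if $p=q$ or a future directed causal curve joins $p$ to $q$. We write $p\ll q$ if some such curve is timelike for all metrics uniformly close to $g$. The sets $J^\pm$ and $I^\pm$ are defined from $\le$ and $\ll$ as usual, and $I(p,q)=I^+(p)\cap I^-(q)$. Let $\hat\mu(s)=(s,\hat y(s))$ be a smooth timelike curve and let $p_\pm=\hat\mu(s_\pm)$, $s_-<s_+$. Let $V$ be an open neighborhood of $\hat\mu([s_-,s_+])$ with compact closure in $(0,T_0)\times\mbr^3$. For small $f\in C_0^\infty(V)$ we solve
\begin{equation}\label{eqsem}
\square_g u+w(x,u,\nabla u)=f\ \text{ for } t<T_0,\qquad u=0\ \text{ for } t<0,
\end{equation}
and we call $L(f)=u|_V$ the source-to-solution map. The question is whether $L$ determines $g$ in the causal diamond $I(p_-,p_+)$.

For smooth metrics, the conformal class was determined for $w=a(x)u^2$ in \cite{KLU}, for general $w(x,u)$ by Lassas, Uhlmann and Wang \cite{LUW}, and for quadratic derivative terms by Wang and Zhou \cite{WZ}. Later work treats disjoint sources and receivers \cite{FLO}, boundary data \cite{HUZ,UZ}, general nonlinear terms \cite{CLZ} and the Einstein equations \cite{KLOU}. These papers use conormal waves or Gaussian beams, whose construction requires many derivatives of $g$. Non-smooth coefficients in the \emph{nonlinear term} have been recovered on smooth or flat backgrounds \cite{DUW,AT}. For the linear equation, the boundary control method applies to rough metrics that are independent of time \cite{AKKLT}, and uniqueness for smooth time-dependent metrics near the Minkowski metric is proved in \cite{ORS}. We know of no earlier result that determines a general time-dependent metric of class $C^{1,1}$ or lower from waves.

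We make two assumptions on the metric. The first is
\begin{equation}\label{G1}
g_{jk},\ g^{jk},\ \Gamma^j \text{ are bounded and Lipschitz, and } g^{00}\le -c<0. \tag{G1}
\end{equation}
The condition on $\Gamma^j$ is automatic in wave coordinates, where $\Gamma^j=0$. To state the second, let $\Sigma$ be the set of null covectors with $g^{0k}\xi_k>0$. A null bicharacteristic is a locally Lipschitz curve in $\Sigma$ such that, for almost every $s$,
\begin{equation}\label{ham}
\dot x^j=g^{jk}(x)\xi_k,\qquad \dot\xi_l=-\tfrac12 N_l^{jk}\xi_j\xi_k\quad\text{for some } N\in\p g^{-1}(x).
\end{equation}
Here $\p g^{-1}(x)$ is the convex hull of the limits of $(\p_lg^{jk})(x')$ as $x'\to x$ through points of differentiability. The projections of these curves to $M$ are the null geodesics. We assume that they do not branch:
\begin{equation}\label{G2}
\text{only one maximal null bicharacteristic passes through each point of }\Sigma. \tag{G2}
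\end{equation}

Both assumptions hold if $g$ and $g^{-1}$ are bounded in $C^{1,1}$ and $g^{00}\le-c$. They also hold for the impulsive plane wave
\[
g=-dt^2+(1+\varphi)^2(dy^1)^2+(1-\varphi)^2(dy^2)^2+(dy^3)^2,\qquad \varphi=\max(t-y^3,0),
\]
whose curvature is a delta function; here $\varphi$ is smoothly levelled off before it reaches $1$. Indeed, $|g|^{1/2}=1-\varphi^2$ is $C^{1,1}$, which gives \eqref{G1}. The quantities $\eta_1,\eta_2,\xi_0+\eta_3$ are conserved by \eqref{ham}. If $\xi_0+\eta_3\ne0$, they determine the null covector $\xi$ as a Lipschitz function of $x$. Otherwise $\eta_1=\eta_2=0$ and $\dot\xi=0$. This gives \eqref{G2}.

We fix an integer $m\ge3$ and consider real nonlinear terms of two types. The first is
\begin{equation}\label{A1}
w=H(x,u)=\kappa(x)u+a(x)u^m+O(|u|^{m+1}),\qquad a\neq0\text{ on a dense set}, \tag{A1}
\end{equation}
where $H$ and all its $u$-derivatives are bounded and Lipschitz on $M\times[-1,1]$. The second is
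\begin{equation}\label{A2}
\begin{gathered}
w=W^{jk}(x,u)\p_ju\,\p_ku,\qquad W=c(x,u)g^{-1}+u^{m-2}\mcm(x)+O(|u|^{m-1}),\\
\mcm(x)\text{ is not a multiple of } g^{-1}(x)\text{ for a dense set of } x,
\end{gathered}\tag{A2}
\end{equation}
where $W$ is symmetric. In this case the forward problem needs one more derivative. So \eqref{A2} includes the assumption that $g^{jk}$, $\Gamma^j$, and $W$, $c$ with all their $u$-derivatives, are bounded in $C^{1,1}$. The symmetric null forms are the multiples of $g^{-1}$, so the hypothesis of \cite{WZ} corresponds to $m=4$. We prove the following.

\begin{theorem}\label{main}
Let $g^{(1)},g^{(2)}$ satisfy \eqref{G1} and \eqref{G2}, and let $\hat\mu$ be timelike for both. Suppose that $w^{(1)},w^{(2)}$ both satisfy \eqref{A1}, or both satisfy \eqref{A2}, with the same $m\geq 3$. If $m=3$, suppose also that each metric is locally $C^{1,1}$ on a dense open set. If $L^{(1)}(f)=L^{(2)}(f)$ for all small $f\in C_0^\infty(V)$, then the following hold.
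\begin{enumerate}
\item There is a $C^1$ diffeomorphism $\Psi:I^{(1)}(p_-,p_+)\to I^{(2)}(p_-,p_+)$, equal to the identity near $\hat\mu$, such that $\Psi^*g^{(2)}=\Omega^2g^{(1)}$ with $\Omega>0$ continuous.
\item In the case \eqref{A1} with $m\ge4$, we have $|a^{(2)}\circ\Psi|=\Omega^{m-3}|a^{(1)}|$. In particular, $\Psi$ is an isometry for the equation $\square_gu\pm u^m=f$.
\end{enumerate}
\end{theorem}

Lipschitz continuity is a natural threshold for the problem. For H\"older metrics both the energy estimate and basic facts of causality can fail \cite{CDS,CG}. We do not treat branching light rays. We also do not treat $m=2$, which is the case considered in \cite{KLU}.

The proof does not observe singularities. We first show that $L$ determines the integrals of $u^{m-2}v$, with a weight, along all light rays issued from $V$. Here $u$ is any linear wave sent from $V$, and $v$ is any backward wave from $V$. By finite speed of propagation, such an integral vanishes unless the ray meets both the future of the source of $u$ and the past of the source of $v$ at a common point. We prove a converse. It gives the earliest arrival times of light from each point of the ray, and these determine the conformal class. Thus the absence of a signal follows from a statement about supports, and no asymptotic expansion of the waves is needed. The cancellation of null forms, found in \cite{WZ} by computing symbols, follows here from an integration by parts.

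Several ingredients come from earlier work. Higher order linearization, earliest arrival times, and the corner argument showing that these times separate points are from \cite{KLU}. Products of two beams with their conjugates were used for $m\ge4$ on known smooth backgrounds in \cite{LLPT}. Averaging over wave packets in order to handle rough coefficients comes from the study of Wigner measures \cite{LP,AFFGP,FLP}; see \cite{BDL} for waves with $C^1$ metrics. The weak continuity of null forms is a standard case of compensated compactness; see for example \cite{HL}. Differential inclusions are used for geodesics of impulsive waves in \cite{PSSS}. The use of null geodesics to prove that $\Psi$ is differentiable goes back to \cite{HKM}.

In Section \ref{asym} we solve \eqref{eqsem} and compute the second variation of $L$. In Section \ref{secpack} we construct wave packets that follow light rays on average. Section \ref{secinter} contains the ray integrals and their non-vanishing, and Section \ref{secinv} completes the proof.

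\section{Well-posedness and the second variation}\label{asym}
Throughout, $t$ ranges over a bounded interval containing $[0,T_0]$, and $L^pH^s$ means $L^p_tH^s_y$. Let $P=\square_g+\kappa$, with $\kappa=0$ in the case \eqref{A2}. It is symmetric with respect to $dV=|g|^{1/2}dx$. We put
\[
G^{jk}=|g|^{1/2}g^{jk},\qquad \p_nu=G^{0k}\p_ku,\qquad \|u(t)\|_s=\|u(t)\|_{H^s}+\|\p_nu(t)\|_{H^{s-1}}.
\]
We denote by $g_\delta$ the smooth metric whose inverse is the mollification of $g^{-1}$ at scale $\delta$.

We use the following facts about Lipschitz metrics \cite{CG}. The relation $\ll$ is open. Uniform limits of $g$-causal curves, or of $g_\delta$-causal curves with $\delta\to0$, are $g$-causal. If $p\le q\ll r$ or $p\ll q\le r$, then $p\ll r$. Since causal curves have bounded speed $|dy/dt|$, it follows that $\le$ is closed and that $J^+(p)\cap J^-(q)$ is compact.

\begin{lemma}\label{energy}
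The Cauchy problem for $P$ is well posed, and
\begin{equation}\label{eqen}
\|u(t)\|_s\le C\big(\|u(t_0)\|_s+\|Pu\|_{L^1H^{s-1}}\big),\qquad s=0,1,2.
\end{equation}
This also holds for $s=-1$ if $Pu=0$, and for $s=3$ in the case \eqref{A2}. Supports propagate along causal curves.
\end{lemma}
\begin{proof}
The case $s=1$ is the usual energy estimate, which uses one bounded derivative of $g^{jk}$. For $s=2,3$, divide the equation by $g^{00}$ and differentiate in $y$. The form $\int(u\,\p_nv-v\,\p_nu)\,dy$ is conserved for solutions of $Pu=Pv=0$, and it makes $\|\cdot\|_s$ dual to $\|\cdot\|_{1-s}$. This gives $s=0,-1$ for such solutions. For $s=0$ we include sources by Duhamel's formula, since Lipschitz functions are multipliers on $H^{-1}$. Existence and the support property follow by mollifying the coefficients and passing to the limit.
\end{proof}

Let $Q$ and $Q^*$ be the forward and backward inverses of $P$. For an open set $A\subset V$, let $E^+(A)$ consist of the complex valued waves $Qf$, where $f\in L^1H^1$ has compact support in $A$. Define $E^-(A)$ in the same way with $Q^*$. These waves are continuous and are supported in $J^\pm(A)$. By Agmon's inequality,
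\begin{equation}\label{agmon}
\|u(t)\|_{L^\infty}\le C\|u(t)\|_1^{1/2}\|u(t)\|_2^{1/2}.
\end{equation}

Let $X_s$ be the space with norm $\sup_t\|u(t)\|_s$. Take $s=2$ in the case \eqref{A1} and $s=3$ in the case \eqref{A2}. By the Sobolev product rules, $u\mapsto w-\kappa u$ is a smooth map from a neighborhood of $0$ in $X_s$ to $L^1H^{s-1}$, and it vanishes to second order at $0$. By the implicit function theorem, \eqref{eqsem} has a unique small solution in $X_s$, which depends smoothly on small $f\in L^1H^{s-1}$.

From now on we assume the hypotheses of Theorem \ref{main}. We drop the index $(1)$ and replace the index $(2)$ by a tilde. If $u=Qf$ and $v=Q^*\psi$, then $\tilde u=\tilde Qf$ and $\tilde v=\tilde Q^*\psi$ denote the waves with the same sources.

Differentiating $L=\tilde L$ at $0$, we get $Qf=\tilde Qf$ in $V$ for smooth $f$ supported in $V$, and by density for $f\in L^2$ with compact support in $V$. Taking $f=P\phi$ with $\phi\in C_0^\infty(V)$ gives $\tilde QP\phi=\phi$ in $V$, so $P\phi=\tilde P\phi$. Hence
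\begin{equation}\label{sameV}
P=\tilde P\quad\text{and}\quad g=\tilde g\qquad\text{in } V.
\end{equation}

\begin{prop}\label{second}
Let $u=Qf$ and $v=Q^*\psi$ with real $f,\psi\in C_0^\infty(V)$.
\begin{enumerate}
\item In the case \eqref{A1}, for all $z\in E^+(V)$,
\[
\int a\,u^{m-2}v\,|z|^2\,dV=\int\tilde a\,\tilde u^{m-2}\tilde v\,|\tilde z|^2\,d\tilde V .
\]
\item In the case \eqref{A2}, let $z_n=Q\phi_n\in E^+(V)$, where $\phi_n$ is bounded in $L^1L^2$ and tends to $0$ in $L^1H^{-1}$. Then
\[
\int u^{m-2}v\,\mcm(dz_n,d\bar z_n)\,dV-\int\tilde u^{m-2}\tilde v\,\tilde\mcm(d\tilde z_n,d\bar{\tilde z}_n)\,d\tilde V\longrightarrow0 .
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $u_\eps=\eps u+O(\eps^2)$ solve \eqref{eqsem} with source $\eps f$, and let $P_\eps$ be the linearization of the equation at $u_\eps$. In the case \eqref{A1}, $P_\eps-P$ is a potential of size $O(\eps)$ in $L^\infty H^1$. In the case \eqref{A2}, $P_\eps-P=Z^j\p_j+Z'$, where $Z,Z'$ are $O(\eps)$ in $L^\infty H^2$ and $\operatorname{div}Z$ is $O(\eps)$ in $L^\infty H^1$. In both cases, $P_\eps-P$ and $P_\eps^*-P$ map $X_s$ to $L^1H^{s-1}$ with norm $O(\eps)$ for $s=1,2$.

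Let $z_\eps$ be the forward solution of $P_\eps z_\eps=\phi$, and $v_\eps$ the backward solution of $P^*_\eps v_\eps=\psi$. By Lemma \ref{energy} and duality,
\begin{equation}\label{pert}
\|v_\eps-v\|_{X_2}\le C\eps,\quad \|z_\eps-Q\phi\|_{X_1}\le C\eps\|\phi\|_{L^1L^2},\quad \|z_\eps\|_{L^\infty L^2}\le C\|\phi\|_{L^1H^{-1}}.
\end{equation}
Differentiating \eqref{eqsem} twice with respect to the source gives, for $\phi\in C_0^\infty(V)$,
\[
\mcu(\eps,\phi):=\int v_\eps\,w''(u_\eps)[z_\eps,\bar z_\eps]\,dV=-\int\psi\,L''(\eps f)[\phi,\bar\phi]\,dV .
\]
Thus $\mcu=\tilde\mcu$. By continuity this holds for all $\phi\in L^1L^2$ with compact support in $V$. In the case \eqref{A1}, we divide by $\eps^{m-2}$ and let $\eps\to0$ to obtain (1).

In the case \eqref{A2}, fix $\eps$, take $\phi=\phi_n$ and let $n\to\infty$. By \eqref{pert}, $z_\eps$ is bounded in $X_1$ and tends to $0$ in $L^\infty L^2$, hence also in $L^\infty L^3$. So the terms of $w''$ that contain an undifferentiated factor $z_\eps$ or $\bar z_\eps$ contribute $o(1)$. The remaining term is $2W(x,u_\eps)(dz_\eps,d\bar z_\eps)$. For its null part, with $c=c(x,u_\eps)$, we have
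\[
\int v_\eps c\,g^{-1}(dz_\eps,d\bar z_\eps)\,dV=-\int\bar z_\eps\big(v_\eps c\,\square_gz_\eps+g^{-1}(d(v_\eps c),dz_\eps)\big)\,dV\longrightarrow0,
\]
because $\square_gz_\eps$ is bounded in $L^1L^2$ and $d(v_\eps c)\in L^\infty L^6$. Using \eqref{pert} again,
\[
\mcu(\eps,\phi_n)=2\eps^{m-2}\int u^{m-2}v\,\mcm(dz_n,d\bar z_n)\,dV+O(\eps^{m-1})+o(1),
\]
where the $O$ term is uniform in $n$. We subtract the same formula for $\tilde\mcu$, let $n\to\infty$, divide by $\eps^{m-2}$ and let $\eps\to0$. This proves (2).
\end{proof}

\section{The construction of wave packets}\label{secpack}
We begin with the null flow. On $\Sigma$, the quantity $\dot t=g^{0k}\xi_k$ is comparable to $|\xi|$. So $\log|\xi|$ and $dy/dt$ are uniformly Lipschitz functions of $t$ along null bicharacteristics, for $g$ and for $g_\delta$. The map $x\mapsto\p g^{-1}(x)$ is upper semicontinuous with compact convex values, and the derivative of $g_\delta^{-1}$ at $x$ is an average of its values near $x$. Hence locally uniform limits of null bicharacteristics of $g$, or of $g_\delta$ with $\delta\to0$, solve \eqref{ham}.

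By the Arzel\`a--Ascoli theorem and \eqref{G2}, we obtain a continuous flow $\Phi_s$ on $\Sigma$, whose orbits reach all values of $t$. It is the locally uniform limit of the flows of $g_\delta$. Therefore it preserves the Liouville measure $d\ell=dx\,d\eta/\dot t$. We extend it to $-\Sigma$ by symmetry. For $\zeta\in\Sigma$ we denote by $\gamma_\zeta(s)$, $s\ge0$, the projection of $\Phi_s\zeta$, and we call it the \emph{ray} issued from $\zeta$.

We next recall semiclassical measures; see \cite{LP} and \cite[Chap.\ 5]{Zw}. Let $z_h$, $h\to0$, be bounded in $L^2_{\rm loc}(M;\mck)$, where $\mck$ is a Hilbert space. Along a subsequence, there is a positive measure $\mu$ on $T^*M$ such that $\langle b(x,hD)z_h,z_h\rangle_{L^2(dV)}\to\int b\,d\mu$ for $b\in C_0^\infty(T^*M)$. If $h^2\p^2z_h$ is also bounded, then for compactly supported continuous $F,F^{jk}$,
\begin{equation}\label{quad}
\int\big(F|z_h|^2+h^2F^{jk}\langle\p_jz_h,\p_kz_h\rangle_\mck\big)\,dV\to\int(F+F^{jk}\xi_j\xi_k)\,d\mu .
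\end{equation}
The next lemma shows that $\mu$ is carried by light rays. The pointwise bound on $z_h$ is what allows us to differentiate $g$ only almost everywhere.

\begin{lemma}\label{liou}
Let $z_h$ be $\mck$-valued solutions of $Pz_h=0$ supported in a fixed bounded set, with
\[
\|z_h(t)\|_s\le C_0h^{-s}\quad(s=-1,0,1,2),\qquad \sup_{x,h}|z_h(x)|_\mck<\infty .
\]
Let $\mu$ be a semiclassical measure of $z_h$. Then there is a measure $\nu$ on $(\Sigma\cup-\Sigma)\cap\{t=t_0\}$ with
\begin{equation}\label{super}
\int b\,d\mu=\iint b(\Phi_s\zeta)\,ds\,d\nu(\zeta),\qquad \int(|\xi|^3+|\xi|^{-3})\,d\nu\le CC_0^2 .
\end{equation}
\end{lemma}
\begin{proof}
The equation and the case $s=2$ bound $h^2\p^2z_h$ in $L^2$. Together with the case $s=-1$, this gives $\int(|\xi|^4+|\xi|^{-2})\,d\mu\le CC_0^2$. Since $h^2Pz_h=0$, the measure $\mu$ is carried by $\Sigma\cup-\Sigma$. Its projection to $M$ has bounded density, so $g$ is differentiable $\mu$-almost everywhere.

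Let $B=b(x,hD)$ with $b\in C_0^\infty(T^*M)$, and let $B_k=[\p_k,B]=(\p_{x^k}b)(x,hD)$. At the cost of errors $O(h^\infty)$, we cut off $z=z_h$ in time away from $\supp b$. We test the equation $\p_j(G^{jk}\p_kz)=-|g|^{1/2}\kappa z$ against $Bz$ and $B^*z$ and subtract. With inner products in $L^2(dx)$, this gives
\begin{equation}\label{comm}
\big\langle h^{-1}[G^{jk},B]\,h\p_kz,h\p_jz\big\rangle+\big\langle G^{jk}B_kz,h\p_jz\big\rangle-\big\langle B_jG^{jk}h\p_kz,z\big\rangle=O(h).
\end{equation}
Put $\mu_0=|g|^{-1/2}\mu$. The last two terms together tend to $-2i\int G^{jk}\xi_j\p_{x^k}b\,d\mu_0$.

For the first term, write $BF(x)=\int k(x,\omega)F(x-h\omega)\,d\omega$. The kernel $k$ has compact support in $x$ and decays rapidly in $\omega$. For each entry $G$ of the matrix,
\[
h^{-1}[G,B]=i\,\p_lG\,(\p_{\xi_l}b)(x,hD)+R_h,\qquad R_hF(x)=\int e_h(x,\omega)k(x,\omega)F(x-h\omega)\,d\omega,
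\]
where $e_h=h^{-1}(G(x)-G(x-h\omega))-\omega\cdot\p G(x)$. We have $|e_h|\le C|\omega|$, and $e_h\to0$ for almost every $x$. So $R_h$ is uniformly bounded on $L^2$, and its norm from $L^\infty$ to $L^2$ tends to $0$. Mollifying $z$ at scale $\delta h$ writes $h\p z$ as the sum of a term of size $O(1/\delta)$ in $L^\infty$ and a term of size $O(\delta)$ in $L^2$. Hence $R_h(h\p z)\to0$ in $L^2$.

The functions $\langle(\p_{\xi_l}b)(x,hD)h\p_kz,h\p_jz\rangle_\mck$ are bounded in $L^2$, since the first factor is bounded in $L^\infty$. They therefore converge weakly in $L^2$, and may be tested against $\p_lG^{jk}\in L^\infty$. So the first term of \eqref{comm} tends to $i\int\p_lG^{jk}\xi_j\xi_k\,\p_{\xi_l}b\,d\mu_0$. Since $g^{jk}\xi_j\xi_k=0$ on $\supp\mu$, we obtain
\[
\int\big(g^{jk}\xi_k\,\p_{x^j}b-\tfrac12\p_lg^{jk}\xi_j\xi_k\,\p_{\xi_l}b\big)\,d\mu=0 .
\]

This identity holds separately on $\Sigma$ and on $-\Sigma$. To see this, cut off $b$ in $|\xi|<\delta$ and let $\delta\to0$. On $\Sigma$ write $\dot t\,\mu=\mu_t\,dt$. Then $\p_t\mu_t+\operatorname{div}_{y,\xi}(Y\mu_t)=0$, where $Y$ consists of the $(y,\xi)$ components of the Hamilton field divided by $\dot t$. Also $\iint|Y|^2d\mu_t\,dt<\infty$.

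The superposition principle \cite[Lemma 8.1.2, Theorem 8.2.1]{AGS} states that a positive finite solution of a continuity equation with such a Borel field is the family of time marginals of a measure on its absolutely continuous integral curves. By Fubini's theorem, almost every one of these curves lies in $\Sigma$ and spends zero time where $g$ is not differentiable. It is therefore a null bicharacteristic, and by \eqref{G2} it is determined by its value at $t_0$. Arguing in the same way on $-\Sigma$, we get the formula in \eqref{super}. The bound on $\nu$ follows from that on $\mu$, as $ds=dt/|\dot t|$.
\end{proof}

Now fix $x_0=(t_0,y_0)$, and define $\tau(\eta)$ by $(x_0,\tau(\eta),\eta)\in\Sigma$. For a nonzero $\beta\in C_0^\infty(\mbr^3\setminus0)$, let
\[
U(t,y)=\int e^{i(t\tau(\eta)+y\cdot\eta)}\beta(\eta)\,d\eta,\qquad K=\{(x_0,\tau(\eta),\eta):\eta\in\supp\beta\}.
\]
Then $g^{jk}(x_0)\p_j\p_kU=0$. Put $U_{h,y'}(x)=U((x-(t_0,y'))/h)$, and fix $\chi\in C_0^\infty(\mbr^3)$ equal to $1$ near $y_0$. For $y'$ near $y_0$, the \emph{wave packet} $u_{h,y'}$ is the solution of
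\[
Pu=0,\qquad (u,\p_nu)=\chi\cdot\big(U_{h,y'},\,G^{0k}(x_0)\p_kU_{h,y'}\big)\ \text{ at } t=t_0 .
\]
The cutoff changes the data by $O(h^\infty)$. So by Lemma \ref{energy},
\begin{equation}\label{packet}
\|u_{h,y'}(t)\|_s\le Ch^{3/2-s}\quad(s=-1,0,1,2),\qquad \|u_{h,y'}(t)\|_1\ge h^{1/2}/C.
\end{equation}
We do not claim that each packet follows the light rays through $K$. The next result says that they do so on average.

\begin{prop}\label{beam}
There are $r_n,h_n\to0$ and a nonzero finite measure $\nu$ on $K$ with the following property. Let $\mathbb E_n$ denote the mean over $|y'-y_0|<r_n$, and let $u=u_{h_n,y'}$. Then, for all compactly supported continuous $F,F^{jk}$,
\begin{equation}\label{eqbeam}
h_n^{-3}\,\mathbb E_n\int\big(F|u|^2+h_n^2F^{jk}\p_ju\,\p_k\bar u\big)\,dV\to\int_K\int(F+F^{jk}\xi_j\xi_k)(\Phi_s\zeta)\,ds\,d\nu(\zeta).
\end{equation}
The same $r_n,h_n$ can be used for finitely many choices of $\beta$ and $P$.
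\end{prop}
\begin{proof}
Fix a small $r$. Let $\mck$ be the $L^2$ space of the ball $|y'-y_0|<r$ with normalized measure, and let $z_h(x)=h^{-3/2}(u_{h,y'}(x))_{y'}\in\mck$. By \eqref{packet}, $\|z_h(t)\|_s\le C_0h^{-s}$ with $C_0$ independent of $r$.

For a unit vector $e\in\mck$, the Cauchy data of $\langle z_h,e\rangle_\mck$ are, up to $O(h^\infty)$, convolutions of $\bar e$ with rescaled Schwartz functions. By Young's inequality and \eqref{eqen}, $\|\langle z_h,e\rangle(t)\|_s\le C_rh^{3/2-s}$ for $s=1,2$. Then \eqref{agmon} gives $|z_h(x)|_\mck\le C_r$. So Lemma \ref{liou} applies along a subsequence, and gives measures $\mu_r,\nu_r$.

By finite speed of propagation, $\nu_r$ is supported over $|y-y_0|\le r$. By the bound in \eqref{super}, along some sequence $r\to0$ the measures $\nu_r$ converge to a measure $\nu$ supported over $x_0$. The convergence holds against continuous functions of size $O(|\xi|+|\xi|^{-1})$. The lower bound in \eqref{packet} shows that $\nu\ne0$. Now \eqref{quad}, the continuity of $\Phi_s$ and a diagonal argument give \eqref{eqbeam}, once we show that $\supp\nu\subset K$.

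Let $\omega\in C_0^\infty(\mbr^3\setminus0)$ equal $1$ near $\supp\beta$. Put $b_1=1-\omega(\eta)$, $b_2=\omega(\eta)(\xi_0-\tau(\eta))$ and $B_i=b_i(hD)$. Then $B_iU_{h,y'}=0$. On $t=t_0$ we have $g-g(x_0)=O(|y-y_0|)$. The Cauchy data and the equation therefore give, for $u=u_{h,y'}$,
\[
h^{|\alpha|}\|\p^\alpha(u-U_{h,y'})(t_0)\|_{L^2}\le C(r+h)h^{3/2},\qquad|\alpha|\le2 .
\]
Hence $\|B_iu(t_0)\|_1\le C(r+h)h^{1/2}$.

Let $P'=P/g^{00}$. Its coefficients are Lipschitz, and the coefficient of $\p_t^2$ is $1$. So $[P',\omega(hD_y)]$ and $[P',(\tau\omega)(hD_y)]$ are uniformly bounded from $X_1$ to $L^\infty L^2$. Moreover $hD_tu$ is $O(h^{1/2})$ in $X_1$, and $P'hD_tu=[P',hD_t]u$ is $O(h^{1/2})$ in $L^\infty L^2$. Thus $P'B_iu$ is $O(h^{1/2})$ in $L^\infty L^2$, and \eqref{eqen} gives
\[
\|B_iu(t)\|_1\le C(r+h+|t-t_0|)h^{1/2}.
\]
It follows that $\int_{|t-t_0|<\delta}|b_i|^2|\xi|^2d\mu_r\le C\delta(r+\delta)^2$. We let $r\to0$, divide by $\delta$ and let $\delta\to0$. This shows that $b_1=b_2=0$ on $\supp\nu$. Since $\omega$ is arbitrary, $\supp\nu\subset K$.
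\end{proof}

We now send these packets from the measurement set. Let $x_0\in A\subset V$ with $A$ open. Let $\theta(t)$ be a smooth function that increases from $0$ to $1$ on $[t_0,t_0+\delta]$. If $\delta$ and $\supp\chi$ are small, then by \eqref{sameV} the packets of $P$ and $\tilde P$ coincide and are supported in $A$ for $|t-t_0|\le\delta$. In particular, the construction gives $\nu=\tilde\nu$. The source $f=[P,\theta]u_{h,y'}$ is supported in $A$. It is a combination of $u_{h,y'}$ and $\p_nu_{h,y'}$ with Lipschitz coefficients, so
\begin{equation}\label{source}
Qf=\theta u_{h,y'},\qquad\tilde Qf=\theta\tilde u_{h,y'},\qquad\|f\|_{L^1H^{s-1}}\le C_\theta h^{3/2-s}\quad(s=0,1,2).
\end{equation}
Formula \eqref{eqbeam} holds for $\theta u$, with a factor $\theta^2$ on the right. After letting $n\to\infty$, we let $\delta\to0$, divide by $\nu(K)$, and shrink $K$ to a point $\zeta$. The right side then becomes the integral of $F+F^{jk}\xi_j\xi_k$ over the ray issued from $\zeta$, and likewise for $\tilde g$. We call this procedure \emph{passing to the ray}. It gives the following.

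\begin{cor}\label{toray}
Let $F,\tilde F$ be continuous and vanish for $t\ge T_0$. Suppose that $\int F|z|^2dV=\int\tilde F|\tilde z|^2d\tilde V$ for all $z\in E^+(A)$. Then $\int_{\gamma_\zeta}F\,ds=\int_{\tilde\gamma_\zeta}\tilde F\,ds$ for all $\zeta\in\Sigma$ over $A$. The same holds for $E^-(A)$ and past directed rays.
\end{cor}

Taking $\tilde F=0$, we see that the waves in $E^+(A)$ cannot all vanish near a point of a ray issued from $A$. The same is true of $E^-(A)$ and past directed rays.

\section{The nonlinear interaction of waves along light rays}\label{secinter}
Put $\alpha(x,\xi)=a(x)$ in the case \eqref{A1}, and $\alpha(x,\xi)=\mcm^{jk}(x)\xi_j\xi_k$ in the case \eqref{A2}. A quadratic form that vanishes on an open part of the null cone is a multiple of the metric. So $\alpha\neq0$ on a dense open subset of $\Sigma$. For $\zeta\in\Sigma$ over $V$, $u_j\in E^+(V)$ and $v\in E^-(V)$, define
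\[
\mci(\zeta;u_1,\dots,u_{m-2},v)=\int_{s\ge0}\alpha(\Phi_s\zeta)\,(u_1\cdots u_{m-2}v)(\gamma_\zeta(s))\,ds .
\]

\begin{prop}\label{rayid}
We have $\mci(\zeta;u_1,\dots,u_{m-2},v)=\tilde\mci(\zeta;\tilde u_1,\dots,\tilde u_{m-2},\tilde v)$.
\end{prop}
\begin{proof}
By polarization and \eqref{agmon}, we may assume that all $u_j$ are equal and that the sources are real and smooth. In the case \eqref{A1}, combine Proposition \ref{second}(1) with Corollary \ref{toray}. In the case \eqref{A2}, it follows from \eqref{source} that Proposition \ref{second}(2) applies to $z_n=h_n^{-1/2}\theta u_{h_n,y'_n}$ for any choice of $y_n'$. So its conclusion holds uniformly in $y'$. We take the mean $\mathbb E_n$ and pass to the ray.
\end{proof}

To decide when $\mci$ vanishes, we introduce a family of observers. Choose $s_1<s_-$, $s_2>s_+$ and a small open ball $\mathbb B\subset\mbr^3$ about $0$, such that the curves
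\[
\hat\mu_b(s)=(s,\hat y(s)+b),\qquad s\in[s_1,s_2],\quad b\in\mathbb B,
\]
are timelike and lie in $V$. We also require that $\hat\mu_b(s_1)\ll p_-$ and $p_+\ll\hat\mu_b(s_2)$ by curves in $V$. For $s_1<t(x)<s_2$, the arrival and departure times are
\[
T_b^+(x)=\min\big(\{s:x\le\hat\mu_b(s)\}\cup\{s_2\}\big),\qquad T_b^-(x)=\max\big(\{s:\hat\mu_b(s)\le x\}\cup\{s_1\}\big).
\]
For $s<s_2$ we have $x\ll\hat\mu_b(s)$ if and only if $s>T_b^+(x)$, and similarly for $T_b^-$. Since $\le$ is closed and $\ll$ is open, $T_b^\pm(x)$ is continuous in $(x,b)$.

We say that $b$ \emph{avoids} a ray if $\hat\mu_b$ does not meet the maximal geodesic containing the ray. For a given ray this holds for a dense open set of $b$.

We will often use the following \emph{corner argument}. If a path from $p$ to $q$ consists of two future directed null geodesic segments with different directions at the junction, then $p\ll q$. Indeed, a short chord across the junction is timelike.

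\begin{lemma}\label{arrival}
Suppose that $T_b^+(x)<s_2$ and $x\notin\hat\mu_b$, and let $q=\hat\mu_b(T_b^+(x))$.
\begin{enumerate}
\item There is a null geodesic from $x$ to $q$. We call any such geodesic a first ray.
\item If $b$ avoids a ray through $x$, then $T_b^+(x')<T_b^+(x)$ for the earlier points $x'$ of that ray.
\item Suppose that the first ray is unique, and let $\xi_x,\xi_q$ be its covectors at $x$ and $q$. Then $T_b^+$ is strictly differentiable at $x$, with differential $\vartheta=\xi_x/\xi_q(\dot{\hat\mu}_b)$. That is,
\[
T_b^+(x')-T_b^+(x'')=\vartheta\cdot(x'-x'')+o(|x'-x''|)\qquad\text{as } x',x''\to x.
\]
\end{enumerate}
The time reversed statements hold for $T_b^-$.
\end{lemma}
\begin{proof}
By the facts recalled in Section \ref{asym}, the arrival times $T^+_{b,\delta}$ of $g_\delta$ converge to $T_b^+$ locally uniformly. The metrics $g_\delta$ are smooth and globally hyperbolic, so they have first rays. A subsequence of these converges to a first ray of $g$, which proves (1). In (2), the first ray is not tangent to the given ray at $x$, by \eqref{G2}. So $x'\ll q$ by the corner argument.

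For (3), let $\eps>0$. By uniqueness and compactness, if $\delta$ is small and $x'$ lies in a small ball about $x$, the normalized covector of any $g_\delta$-first ray from $x'$ is within $\eps$ of $\vartheta$. By the first variation formula for light rays, this covector is a supergradient of $T^+_{b,\delta}$ at $x'$. Thus the continuous function $T^+_{b,\delta}(x')-\vartheta\cdot x'$ has upper Dini derivative at most $\eps$ at every point of the ball and in every unit direction. So it is $\eps$-Lipschitz there. Now let $\delta\to0$.
\end{proof}

For the rest of this section, consider the following configuration:
\begin{equation}\label{config}
\begin{gathered}
\zeta\in\Sigma\text{ lies over } V,\quad x\in\gamma_\zeta,\quad b,b'\text{ avoid }\gamma_\zeta,\quad T_b^-(x)>s_1,\quad T_{b'}^+(x)<s_2,\\
p=\hat\mu_b(T_b^-(x)),\qquad q=\hat\mu_{b'}(T^+_{b'}(x)).
\end{gathered}
\end{equation}
These conditions are stable under small changes of $(\zeta,x)$, and $p,q$ depend continuously on $x$. By Lemma \ref{arrival}(2),
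\begin{equation}\label{onept}
\gamma_\zeta\cap J^+(p)\cap J^-(q)=\{x\}.
\end{equation}
Let $\mco$ be any sufficiently small closed ball about $x$. Then, for small neighborhoods $\mcw\subset\Sigma$ of $\zeta$, $A$ of $p$ and $B$ of $q$, and for all $\zeta'\in\mcw$,
\begin{equation}\label{local}
\begin{gathered}
\gamma_{\zeta'}\cap J^+(\bar A)\cap J^-(\bar B)\subset\mco,\\
\text{a null geodesic that meets $\hat\mu_b$ meets $\gamma_{\zeta'}$ at most once in $\mco$.}
\end{gathered}
\end{equation}
The first property follows from \eqref{onept} by compactness. The second holds because the velocities $dy/dt$ of the two curves are nearly constant in $\mco$, and are a fixed distance apart since $b$ avoids $\gamma_\zeta$.

We will also average over rays. Let $F\ge0$ be continuous with compact support in $\mcw$. By the invariance of $d\ell$, for continuous $\phi$ vanishing for $t\geq T_0$,
\begin{equation}\label{average}
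\begin{gathered}
\int F(\zeta')\int_{s\ge0}\alpha(\Phi_s\zeta')\phi(\gamma_{\zeta'}(s))\,ds\,d\ell(\zeta')=\int\rho_\alpha\,\phi\,dV,\\
\rho_\alpha(x')=|g(x')|^{-1/2}\int_{\Sigma_{x'}}\alpha(x',\xi)\int_{s\ge0}F(\Phi_{-s}(x',\xi))\,ds\,\frac{d\eta}{\dot t}.
\end{gathered}
\end{equation}
The function $\rho_\alpha$ is continuous. We define $\rho_1\ge0$ in the same way, with $\alpha$ replaced by $1$.

Suppose that a ray $\sigma$ issued from $\hat\mu_b\cap A$ passes through a point $x'=\gamma_{\zeta'}(s')$ in the interior of $\mco$, where $\zeta'\in\mcw$ and $s'>0$. Let $F(\zeta')>0$, and let $\supp F$ shrink to $\zeta'$. By \eqref{local}, the support of $\rho_1$ on $\sigma\cap(\mco\cup J^-(\bar B))$ shrinks to $x'$. Hence, if $\phi$ is supported in $J^-(\bar B)$,
\begin{equation}\label{cross}
\int_\sigma\rho_\alpha\,\phi\,ds=\big(\alpha(\Phi_{s'}\zeta')\phi(x')+o(1)\big)\int_{\sigma\cap\mco}\rho_1\,ds,\qquad\int_{\sigma\cap\mco}\rho_1\,ds>0 .
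\end{equation}

We can now show that the ray integrals do not all vanish.

\begin{prop}\label{nonvan}
Assume \eqref{config}. For any neighborhoods $\mcw$ of $\zeta$, $A$ of $p$ and $B$ of $q$, there are $\zeta'\in\mcw$, $u_j\in E^+(A)$ and $v\in E^-(B)$ such that $\mci(\zeta';u_1,\dots,u_{m-2},v)\ne0$.
\end{prop}
\begin{proof}
Suppose that all these integrals vanish.

\emph{The case $m\ge4$.} Shrink the neighborhoods so that \eqref{local} holds. Every point near $x$ lies on a first ray from $A$ and on a first ray to $B$. By the remark after Corollary \ref{toray}, the points at which some $u\in E^+(A)$ and some $v\in E^-(B)$ are nonzero form a dense open set near $x$. So there are $\zeta'\in\mcw$, $s'>0$ and $u,v$ such that $x'=\gamma_{\zeta'}(s')$ is close to $x$ and
\[
\alpha(\Phi_{s'}\zeta')\,u(x')\,v(x')\ne0.
\]
Let $\sigma$ be the ray that extends a first ray from $\hat\mu_b$ to $x'$. By \eqref{average}, $\int\rho_\alpha u^{m-4}v|z|^2dV=0$ for all $z\in E^+(A)$. Corollary \ref{toray} gives $\int_\sigma\rho_\alpha u^{m-4}v\,ds=0$. This contradicts \eqref{cross}.

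\emph{The case $m=3$.} Moving $(\zeta,x)$ slightly, we may assume that $x=(t_0,y_0)=\gamma_\zeta(s_0)$ with $s_0>0$, that $\alpha(\Phi_{s_0}\zeta)\ne0$, and that $g$ is $C^{1,1}$ near $x$. We then take $\mco$ small and arrange \eqref{local}. We will focus $u$ and $v$ at a common point.

Let $X=\dot\gamma_\zeta(s_0)$. Let $\xi^1,\xi^2\in\Sigma_x$ be the covectors of first rays from $p$ and to $q$. Neither ray is tangent to $X$, so we can scale them so that $\xi^1(X)=\xi^2(X)\ne0$. Define $U_i$ and $K_i$ as in Section \ref{secpack}, with $x_0=x$, from functions $\beta_i\ge0$ that are positive at the spatial part of $\xi^i$ and have small support. The function $\eta\mapsto(\tau(\eta),\eta)\cdot X$ is homogeneous of degree one and nonzero on these supports, so it is a submersion there. Thus the Fourier transform of $s\mapsto U_i(sX)$ is smooth, compactly supported, nonnegative, and positive at $\xi^i(X)$. By Plancherel's formula,
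\begin{equation}\label{flat}
\int_\mbr(U_1\overline{U_2})(sX)\,ds>0 .
\end{equation}

Let $u^i_{h,y'}$ be the corresponding packets. Since $K_1$ is small, the geodesics through $K_1$ lie in a compact subset of $A$ during a short time interval before $t_0$. Let $\theta(t)$ increase from $0$ to $1$ in this interval, and let $\chi_A\in C_0^\infty(A)$ equal $1$ near this compact set. Then
\[
Q\big(\chi_A[P,\theta]u^1_{h,y'}\big)=\theta u^1_{h,y'}-Qe^1_{h,y'},\qquad e^1_{h,y'}=(1-\chi_A)[P,\theta]u^1_{h,y'} .
\]
By \eqref{eqbeam}, $h_n^{-1}\mathbb E_n\|e^1_{h_n,y'}\|^2_{L^2}\to0$. We do the same for $u^2_{h,y'}$, with $B$ and $Q^*$. We can then choose one sequence $y_n'\to y_0$ for which both errors are $o(h_n^{1/2})$ in $L^2$. This gives $u_n^1\in E^+(A)$ and $u^2_n\in E^-(B)$ such that
\[
\|u_n^i\|_{X_s}\le Ch_n^{3/2-s}\quad(s=0,1,2),\qquad \|(u_n^i-u^i_{h_n,y_n'})(t)\|_1=o(h_n^{1/2})\ \text{ for $t$ near $t_0$}.
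\]
By \eqref{agmon}, the last difference tends to $0$ uniformly near $t=t_0$.

Put $x_n=(t_0,y_n')$. The rescaled packets $u^i_{h_n,y'_n}(x_n+h_n\,\cdot)$ are bounded in $L^\infty H^2$, with time derivatives bounded in $L^\infty H^1$. So they are equicontinuous. Any limit solves the equation with coefficients frozen at $x$, and has the Cauchy data of $U_i$. Hence
\begin{equation}\label{near}
u_n^i(x_n+h_n\,\cdot)\to U_i\quad\text{locally uniformly}.
\end{equation}

It remains to control these waves away from the focus. After rotating the $y$ coordinates, the null velocities $dy/dt$ at $x_n$ near that of $X$ are parametrized by their first two components $\omega$, in a small disc $\mathbb D\subset\mbr^2$. Let $y_n(t,\omega)$ be the corresponding geodesics through $x_n$, normalized so that $\dot t$ at $x_n$ is the $t$ component of $X$. For large $n$ they are given by rays $\gamma_{\zeta_n(\omega)}$ with $\zeta_n(\omega)\in\mcw$.

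Near $x$ the geodesic equation has Lipschitz coefficients. So the map
\[
\omega\mapsto(y_n^1,y_n^2)(t,\omega)-(t-t_0)\omega
\]
has Lipschitz constant at most $C|t-t_0|^2$. As $\mco$ is small, this is at most $|t-t_0|/2$ in the time range of $\mco$. A change of variables and the one dimensional Sobolev inequality give
\begin{equation}\label{far}
\int_{\mathbb D}|u_n^i(t,y_n(t,\omega))|^2d\omega\le\frac{C}{|t-t_0|^2}\int\sup_{y^3}|u_n^i|^2dy^1dy^2\le\frac{C\|u_n^i\|_{X_0}\|u^i_n\|_{X_1}}{|t-t_0|^2}\le\frac{Ch_n^2}{|t-t_0|^2}.
\end{equation}

By assumption, $h_n^{-1}\int_{\mathbb D}\mci(\zeta_n(\omega);u_n^1,\overline{u_n^2})\,d\omega=0$. By \eqref{local}, only points of $\mco$ contribute. By \eqref{far}, the part $|t-t_0|>Rh_n$ contributes $O(1/R)$. On the remaining part we use \eqref{near}. Letting $n\to\infty$ and then $R\to\infty$, we get
\[
\int_{\mathbb D}\alpha(x,\xi_\omega)\int_\mbr(U_1\overline{U_2})(sX_\omega)\,ds\,d\omega=0,
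\]
where $X_\omega$ and $\xi_\omega$ are the null vector and covector at $x$ with parameter $\omega$. The integrand is continuous in $\omega$, and by \eqref{flat} it is nonzero when $X_\omega=X$. For $\mathbb D$ small this is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{secinv}
Let $D$ and $\tilde D$ be the two diamonds. A point $x$ lies in $D$ exactly when $T_0^-(x)>s_-$ and $T_0^+(x)<s_+$. In that case $T_b^-(x)>s_1$ and $T_b^+(x)<s_2$ for all $b$. By Lemma \ref{arrival}(1), every $x\in D$ can be written as $\gamma_\zeta(s)$ with $\zeta$ over $V$ and $s>0$. We need one more lemma about first rays.

\begin{lemma}\label{unique}
Let $x\in D$ and $\tilde x\in\tilde D$ satisfy $T_b^+(x)=\tilde T_b^+(\tilde x)$ for all $b$. Let $\sigma$ be a first ray from $x$ to $q\in\hat\mu_b$, and let $q'=\hat\mu_{b'}(s')$ be a point of $\sigma$ slightly before $q$. Then the first rays from $x$ and from $\tilde x$ to $\hat\mu_{b'}$ are unique, and both arrive at $q'$ in the direction of $\sigma$. The same holds for two points of one diamond, and with time reversed.
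\end{lemma}
\begin{proof}
We have $T_{b'}^+(x)=s'$, for otherwise $x\ll q'\le q$. So the first rays from both points end at $q'$. The arc of $\sigma$ from $q'$ to $q$ lies in $V$, so it is a null geodesic for both metrics. If a first ray arrived at $q'$ in another direction, the corner argument would give $x\ll q$ or $\tilde x\ll q$. This is false, because $q=\hat\mu_b(T_b^+(x))=\hat\mu_b(\tilde T_b^+(\tilde x))$. Uniqueness now follows from \eqref{G2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the arrival times.} Let $x\in D\cap\gamma_\zeta$, with $\zeta$ over $V$. Let $b,b'$ avoid both $\gamma_\zeta$ and $\tilde\gamma_\zeta$, and define $p,q$ by \eqref{config}. By Propositions \ref{nonvan} and \ref{rayid}, for arbitrarily small $\mcw,A,B$ some ray $\tilde\gamma_{\zeta'}$ with $\zeta'\in\mcw$ meets $\tilde J^+(A)\cap\tilde J^-(B)$. By compactness, there is a point $\tilde x\in\tilde\gamma_\zeta\cap\tilde J^+(p)\cap\tilde J^-(q)$. That is,
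\begin{equation}\label{ineq}
\tilde T_b^-(\tilde x)\ge T_b^-(x),\qquad\tilde T_{b'}^+(\tilde x)\le T_{b'}^+(x).
\end{equation}
So $\tilde x$ satisfies \eqref{config} for $\tilde g$. Exchanging the two spacetimes, we find $x'\in\gamma_\zeta$ with $T_b^-(x')\ge\tilde T_b^-(\tilde x)$ and $T_{b'}^+(x')\le\tilde T_{b'}^+(\tilde x)$. Then $x'=x$ by \eqref{onept}, so both inequalities in \eqref{ineq} are equalities.

By Lemma \ref{arrival}(2), either equality alone determines $\tilde x$ on $\tilde\gamma_\zeta$. The first shows that $\tilde x$ does not depend on $b'$, and the second that it does not depend on $b$. By continuity,
\begin{equation}\label{times}
\tilde T_b^\pm(\tilde x)=T_b^\pm(x)\qquad\text{for all } b\in\mathbb B .
\end{equation}
In particular $\tilde x\in\tilde D$.

\emph{Step 2: the map $\Psi$.} The functions $T_b^+$ separate the points of $D$. Indeed, two points with the same arrival times lie on one null geodesic by Lemma \ref{unique}, and then they coincide by Lemma \ref{arrival}(2). The same is true in $\tilde D$. So \eqref{times} defines a map $\Psi(x)=\tilde x$, and by symmetry it is a bijection from $D$ to $\tilde D$.

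If $x_n\to x$ in $D$, the points $\Psi(x_n)$ stay in a compact set, and each of their limit points satisfies \eqref{times}. Thus $\Psi$ is continuous, and so is its inverse. If $x=\hat\mu_b(s)$, then $T_b^\pm(x)=s$, which forces $\Psi(x)=x$. By Step 1,
\begin{equation}\label{rays}
\Psi(\gamma_\zeta\cap D)=\tilde\gamma_\zeta\cap\tilde D\qquad\text{for all }\zeta\in\Sigma\text{ over } V.
\end{equation}

\emph{Step 3: $\Psi$ is a conformal diffeomorphism.} Fix $x=\gamma_\zeta(s_0)\in D$ with $s_0>0$, and let $\tilde x=\Psi(x)$. Choose $b$ that avoids $\gamma_\zeta$ and $\tilde\gamma_\zeta$. By Lemmas \ref{unique} and \ref{arrival}(3), after a small change of $b$, the functions $T=T_b^+$ and $\tilde T=\tilde T_b^+$ are strictly differentiable at $x$ and $\tilde x$. Their differentials are null covectors of geodesics other than $\gamma_\zeta$ and $\tilde\gamma_\zeta$. So they do not annihilate the tangents of these two rays.

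Every null vector $X$ at $x$ near $\dot\gamma_\zeta(s_0)$ equals $\dot\gamma_{\zeta'}(s_0)$ for some $\zeta'$ near $\zeta$. Let $\tilde X$ be the tangent of $\tilde\gamma_{\zeta'}$ at $\tilde x$. Consider null geodesic segments of parameter length $\Delta s$, of either sign, which shrink to $x$ and whose tangents tend to $X$. They lie on rays issued from covectors that tend to $\zeta'$. By \eqref{rays}, $\Psi$ maps them to segments of the corresponding rays of $\tilde g$, with parameter length $\Delta\tilde s$ and tangents tending to $\tilde X$. Since $T=\tilde T\circ\Psi$,
\[
(dT(X)+o(1))\,\Delta s=(d\tilde T(\tilde X)+o(1))\,\Delta\tilde s.
\]
So the increment of $\Psi$ along such a segment is
\begin{equation}\label{incr}
\Delta\Psi=\big(\lambda(X)\tilde X+o(1)\big)\Delta s,\qquad\lambda(X)=dT(X)/d\tilde T(\tilde X).
\end{equation}

Choose four such vectors $X_i$ that are linearly independent, and define a linear map $\Lambda$ by $\Lambda X_i=\lambda(X_i)\tilde X_i$. For $x',x''$ near $x$, write $x''-x'=\sum c_iX_i$. Starting from $x'$, follow four null geodesic segments of lengths $c_i$ with tangents $X_i+o(1)$. We arrive within $o(|x''-x'|)$ of $x''$. Repeating this from the new point, we converge to $x''$ geometrically. Summing \eqref{incr} and using the continuity of $\Psi$, we obtain
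\[
\Psi(x'')-\Psi(x')=\Lambda(x''-x')+o(|x''-x'|).
\]
Thus $\Psi$ is strictly differentiable at every point, so it is $C^1$. The same holds for $\Psi^{-1}$. By \eqref{incr}, $\Psi^*\tilde g$ vanishes on an open part of the null cone of $g$ at $x$. Hence it is a multiple of $g$, and the factor $\Omega^2$ is positive because the signatures agree. This proves (1).

\emph{Step 4: the conformal factor.} Assume \eqref{A1} with $m\ge4$. Along the rays in \eqref{rays}, define $\lambda$ by $d\Psi(\dot\gamma_\zeta)=\lambda\,\dot{\tilde\gamma}_\zeta$. Then $d\tilde s=\lambda\,ds$, and $\lambda$ is continuous in $(\zeta,s)$.

Let $\sigma$ be a first ray between a point of $D$ and an observer, in either time direction. Let $\tilde\sigma$ be the geodesic of $\tilde g$ with the same covector at the observer. Every subarc of $\sigma$ that has an end at the observer is again a first ray. So $\Psi$ maps $\sigma\cap D$ into $\tilde\sigma$, by Lemma \ref{unique}. Differentiating $T^\pm_{b'}=\tilde T^\pm_{b'}\circ\Psi$ with Lemma \ref{arrival}(3), we see that the covectors of $\sigma$ and $\tilde\sigma$ satisfy $\xi=\Psi^*\tilde\xi$. Therefore
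\begin{equation}\label{affine}
d\tilde s=\Omega^2ds\qquad\text{on first rays}.
\end{equation}

Fix $x_0\in D$. By Lemma \ref{unique}, there is an observer $\hat\mu_{b_1}$ from which the first ray to $x_0$ is unique. Let $\zeta$ be its initial covector, and let $b,b'$ avoid $\gamma_\zeta$ and $\tilde\gamma_\zeta$. Choose balls $\mco,\tilde\mco$ about $x_0,\Psi(x_0)$, and sets $\mcw,A,B$, so that \eqref{local} holds for both metrics.

Let $x$ be near $x_0$. A first ray from $\hat\mu_{b_1}$ to $x$ extends to a ray $\gamma_{\zeta'}$ with $\zeta'\in\mcw$. A first ray from $\hat\mu_b$ to $x$ extends to a ray $\sigma$ issued from $A$. Put $\phi=u_1\cdots u_{m-4}v$, with $u_j\in E^+(A)$ and $v\in E^-(B)$, and let $\tilde\phi$ be the corresponding product for $\tilde g$. Proposition \ref{rayid}, \eqref{average} and Corollary \ref{toray} give
\begin{equation}\label{twobeam}
\int_\sigma\rho_a\,\phi\,ds=\int_{\tilde\sigma}\tilde\rho_{\tilde a}\,\tilde\phi\,d\tilde s .
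\end{equation}

Let $\supp F$ shrink to $\zeta'$. We have $\Psi^*d\tilde V=\Omega^4dV$. So \eqref{average}, \eqref{rays} and \eqref{affine} show that $\tilde\rho_1\circ\Psi=(\Omega(x)^{-2}+o(1))\rho_1$ on neighborhoods shrinking to $x$. Using \eqref{affine} for $\sigma$ as well, we find that the ratio of $\int_{\tilde\sigma\cap\tilde\mco}\tilde\rho_1d\tilde s$ to $\int_{\sigma\cap\mco}\rho_1ds$ tends to $1$. Now \eqref{cross} and \eqref{twobeam} give $a\phi=(\tilde a\tilde\phi)\circ\Psi$ near $x_0$. Hence
\begin{equation}\label{point}
a^2\,|u_1|^2\cdots|u_{m-4}|^2|v|^2=\big(\tilde a^2\,|\tilde u_1|^2\cdots|\tilde u_{m-4}|^2|\tilde v|^2\big)\circ\Psi
\end{equation}
in a neighborhood of $x_0$ that does not depend on the waves.

We remove the waves one at a time. Suppose that $N,N'$ are continuous and that $N|v|^2=N'|\tilde v\circ\Psi|^2$ in this neighborhood for all $v\in E^-(B)$. Multiply by a test function $\chi$ supported there, integrate against $dV$, and apply Corollary \ref{toray}. For a past directed ray $\sigma'$ from $B$ we get
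\[
\int_{\sigma'}\chi N\,ds=\int_{\tilde\sigma'}(\chi N'\Omega^{-4})\circ\Psi^{-1}\,d\tilde s .
\]
Take for $\sigma'$ the extension of a first ray from $x$ to $\hat\mu_{b'}$, and concentrate $\chi$ at an interior point of that first ray. By \eqref{affine}, $N=\Omega^{-2}N'$ at this point. By continuity the same holds at $x$, for every $x$ near $x_0$.

The same argument applies to each $u_j$, with first rays from $\hat\mu_b$. There are $m-3$ waves in \eqref{point}. We conclude that $a^2=\Omega^{-2(m-3)}(\tilde a\circ\Psi)^2$ at $x_0$, which proves (2).
\end{proof}

\end{document}
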